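\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dep}{dep}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Asymptotic series for the variance and the distribution\\ of intrinsic volumes of random polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K_n$ be the convex hull of $n$ independent uniform points in a convex body $K\subset\R^d$ with $C^\infty$ boundary of positive curvature. We prove that the variances and covariances of all intrinsic volumes of $K_n$ have complete asymptotic expansions in powers of $n^{-1/(d+1)}$. For the ball the same holds for cumulants of every order. Already for $C^2$ boundaries of positive curvature, the distribution of each intrinsic volume has Edgeworth expansions of every order in total variation. The main tools are a face formula with polynomial weights and a change of variables that straightens all sections of $K$ through a flat of codimension two at once.
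\end{abstract}

\section{Notation}
The dimension $d\ge2$ is fixed. We write $B^d$ for the unit ball, $\kappa_d$ for its volume, $S^{d-1}$ for its boundary, $[T]$ for the convex hull of $T$, and $\vol_j$ for $j$-dimensional volume. The intrinsic volumes are defined by $V(M+rB^d)=\sum_{s}r^{d-s}\kappa_{d-s}V_s(M)$, where $V=V_d$. A boundary is $C^k_+$ if it is of class $C^k$ and has positive Gauss curvature. \emph{Smooth} means $C^\infty$.

Throughout, $K$ is a convex body with $C^2_+$ boundary and $V(K)=1$. A dilation only multiplies $V_s$ by a constant, so the normalization costs nothing. Let $h_K$ be the support function and $x(u)$ the boundary point with outer unit normal $u$. Let $Q(u)$ be the Hessian of $h_K$, a positive definite form on $u^\perp$. The \emph{depth} of $x$ in direction $u$ is $\dep_u(x)=h_K(u)-\langle x,u\rangle$. An oriented hyperplane meeting $K$ is written $H=(u,t)$ and consists of the points of depth $t$. These hyperplanes form a space $\HH$ with measure $dH=du\,dt$. The open cap of $H$ is $C(H)=C(u,t)=\{x\in K:\dep_u(x)<t\}$.

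The convex hull of $n$ independent uniform points of $K$ is $K_n$, and that of a Poisson process of intensity $\lambda$ in $K$ is $\Pi_\lambda$. We denote the $k$th cumulant by $\cum_k$, and we put
\[
\theta=\frac2{d+1},\qquad \eps=n^{-\frac1{d+1}},\qquad N=n^{\frac{d-1}{d+1}},\qquad
n^{[\beta]}=\frac{\Gamma(n+1)}{\Gamma(n+1-\beta)}.
\]
The notation $f\ll g$ means $|f|\le Cg$, and $f\approx g$ means $f\ll g\ll f$. Constants may depend on $K$, on the functional, and on the order of the cumulant or expansion. A relation $f\sim\sum\cdots$ is a complete asymptotic expansion: after any number of terms, the error is of the order of the next power. Finally, $O(n^{-\infty})$ means $O(n^{-A})$ for every $A$.

\section{History and results}
The expectation of $V_s(K_n)$ is known to all orders. B\'ar\'any \cite{Bar92} found the leading term of $V_s(K)-\E V_s(K_n)$, which has order $n^{-2/(d+1)}$. Gruber \cite{Gru96} obtained an asymptotic series for the mean width, and Reitzner \cite{Rei04} did so for every intrinsic volume.

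Much less is known about the variance, whose determination was posed as a major problem by Weil and Wieacker \cite{WW93}. Its order was found by Reitzner \cite{Rei03,Rei05} for the volume and by B\'ar\'any, Fodor and V\'igh \cite{BFV} for all $s=1,\dots,d$: if $\partial K$ is $C^2_+$, then
\begin{equation}\label{order}
\var V_s(K_n)\approx n^{-\frac{d+3}{d+1}}.
\end{equation}
Building on \cite{SY08}, Calka, Schreiber and Yukich \cite{CSY} proved that the normalized variances converge for Poisson polytopes in the ball. Calka and Yukich \cite{CY14} treated the volume and the face numbers in smooth bodies. These works pass to a scaling limit and so give the first term. We know of no published result on the further terms. Our main theorem gives all of them, for a fixed number of points and in every dimension.

\begin{theorem}\label{main}
Let $\partial K$ be $C^\infty_+$ and let $r,s\in\{1,\dots,d\}$. There are constants $a_j=a_j(K,r,s)$ such that
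\[
\cov\big(V_r(K_n),V_s(K_n)\big)\sim\sum_{j=0}^\infty a_j\,n^{-\frac{d+3+j}{d+1}},\qquad n\to\infty.
\]
If $r=s$, then $a_0>0$. For odd $j$ we have $a_j=0$ if $j\le d$ or if $d$ is odd.
\end{theorem}

In particular, $\var V_s(K_n)$ is eventually strictly decreasing and convex in $n$. The proof also shows that fixing the number of points first affects the coefficient $a_2$; see \eqref{second}. For the ball we can treat all cumulants.

\begin{theorem}\label{ball}
Let $K$ be a ball. For $s=1,\dots,d$ and every $k\ge2$ there are constants $a_{k,j}$ such that
\[
\cum_k V_s(K_n)\sim\sum_{j=0}^\infty a_{k,j}\,n^{-k+\frac{d-1-j}{d+1}}.
\]
The same holds for joint cumulants of several intrinsic volumes.
\end{theorem}

Buchta's identity \cite{Buc05} states that the $k$th factorial moment of $n-f_0(K_n)$ is $n^{[k]}\E V(K_{n-k})^k$, where $f_0$ counts vertices. So the two theorems and their proofs also give complete expansions for $\var f_0(K_n)$ and, in the ball, for all cumulants of $f_0(K_n)$.

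We turn to the distribution. Central limit theorems were proved by Reitzner \cite{Rei05} and Vu \cite{Vu06} for the volume, and by Th\"ale, Turchi and Wespi \cite{TTW} for the intrinsic volumes. Lachi\`eze-Rey, Schulte and Yukich \cite{LSY} obtained the rate $N^{-1/2}$ in Kolmogorov distance. Grote and Th\"ale \cite{GT} bounded the cumulants for Poisson polytopes in the ball.

Let $X_n$ be $V_s(K_n)$ standardized to have mean $0$ and variance $1$, and let $\gamma_k=\cum_kX_n$. Let $\phi$ be the standard normal density. Define the Edgeworth densities $g_r$ by
\[
\exp\Big(\sum_{k\ge3}\frac{\gamma_k}{k!}\,x^{k-2}z^k\Big)=\sum_{j\ge0}x^jP_j(z),\qquad
g_r=\sum_{j=0}^rP_j\Big(-\frac d{dy}\Big)\phi .
\]
Thus $g_0=\phi$ and $g_1(y)=\phi(y)\big(1+\gamma_3(y^3-3y)/6\big)$.

\begin{theorem}\label{edge}
Let $\partial K$ be $C^2_+$ and $s\in\{1,\dots,d\}$. Then $\gamma_k\ll N^{1-k/2}$ for every $k\ge3$, and for every $r\ge0$
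\[
\sup_{A\subset\R\ \mathrm{Borel}}\Big|\PP(X_n\in A)-\int_Ag_r(y)\,dy\Big|\ll N^{-\frac{r+1}2}.
\]
\end{theorem}

For the ball, Theorems \ref{ball} and \ref{edge} combine to a pure power series. There are polynomials $q_j$, independent of $n$, such that for every $J$ the law of $X_n$ is within $O(n^{-J/(2d+2)})$ in total variation of the density
\[
\phi(y)\Big(1+\sum_{d-1\le j<J}q_j(y)\,n^{-\frac j{2d+2}}\Big).
\]
We have not been able to extend Theorem \ref{ball} to all bodies with $C^\infty_+$ boundary, because the change of variables in Section \ref{secmain} handles only two hyperplanes. For such bodies the cumulants $\gamma_k$ in Theorem \ref{edge} are therefore bounded but not expanded.

\section{Tools}
For $x\in K$, $u,v\in S^{d-1}$ and $(u,t)\in\HH$ we have
\begin{equation}\label{caps}
V(C(u,t))\approx t^{\frac{d+1}2},\quad
\|x-x(u)\|^2\ll\dep_u(x),\quad
\sqrt{\dep_u(x)}-\sqrt{\dep_v(x)}\ll\|u-v\|.
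\end{equation}
The first two estimates follow by comparing $K$ with inner and outer tangent balls. The third holds because a nonnegative function with bounded second derivatives has a Lipschitz square root. Also $\|x(u)-x(v)\|\approx\|u-v\|$.

For a face $F$ of a polytope $P$, let $\mathcal N(F)$ be the set of unit vectors whose support set in $P$ is $F$. If $\dim P<d$, then $P$ counts as a face of itself. For $u\in\mathcal N(F)$, let $e_m(F,u)$ be the $m$th elementary symmetric function of the eigenvalues of $Q(u)$ restricted to $F^\perp\cap u^\perp$. The next lemma rests on standard facts about area measures \cite{Sch14}.

\begin{lemma}\label{face}
If $P\subset K$ is a nonempty polytope and $1\le s\le d$, then
\[
V_s(K)-V_s(P)=\sum_{j=0}^{s-1}\frac{j!\,(s-1-j)!}{s!\,\kappa_{d-s}}\sum_{\dim F=j}\vol_j(F)\int_{\mathcal N(F)}(h_K-h_P)(u)\,e_{s-1-j}(F,u)\,du,
\]
where $du$ is spherical measure of dimension $d-1-j$.
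\end{lemma}

\begin{proof}
Put $M_\beta=(1-\beta)P+\beta K+rB^d$ with $r>0$. The derivative of $V(M_\beta)$ in $\beta$ is the integral of $h_K-h_P$ against the surface area measure of $M_\beta$. The part of $\partial M_\beta$ with normals in $\mathcal N(F)$ is parametrized by
\[
(y,u)\mapsto(1-\beta)y+\beta x(u)+ru,\qquad y\in F,\ u\in\mathcal N(F).
\]
The differential is block triangular, with determinant $(1-\beta)^j\det\big((\beta Q(u)+rI)|_{F^\perp\cap u^\perp}\big)$. Integrate over $0\le\beta\le1$ and compare the coefficients of $r^{d-s}$.
\end{proof}

From now on $\Psi$ is a fixed linear combination of $V_1,\dots,V_d$ with nonnegative coefficients, and $D(P)=\Psi(K)-\Psi(P)$. Joint cumulants are recovered from these combinations by polarization. We push the integrals in Lemma \ref{face} forward under $u\mapsto(u,h_K(u)-h_P(u))$. This gives a positive measure $\xi=\xi_P$ on $\HH$ of total mass $D(P)$. For the empty set we put $\xi=0$ and $D=0$. Over an open set of directions, $\xi_P$ depends only on the restriction of $h_P$ to that set. Moreover, for every $P$,
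\begin{equation}\label{local}
\xi_P(U\times[0,t])\ll t^{\frac{d+1}2}\qquad\text{if }\operatorname{diam}U\ll\sqrt t.
\end{equation}
Indeed, by the parametrization above, the left side is $\ll t$ times the area of the part of $\partial(P+K+B^d)$ whose normals $u\in U$ satisfy $h_K(u)-h_P(u)\le t$. By \eqref{caps}, this part of a convex surface lies in a ball of radius $O(\sqrt t)$.

Let $P$ be the hull of a sample in general position. Then
\[
\xi(dH)=\sum_x\I(C(H)\text{ contains no sample point})\,\omega_x(dH),
\]
where $x=\{x_0,\dots,x_j\}$ runs over the subsets of the sample with $0\le j\le d-1$. The measure $\omega_x$ lives on the hyperplanes through $x$, and its mass is bounded. Put $\delta_H(y)=\delta(\dep_u(y)-t)$. By the coarea formula, $\prod_i\delta_H(x_i)\,dH$ is spherical measure on the normals of $[x]$, divided by $j!\vol_j([x])$. Hence
\begin{equation}\label{omega}
\omega_x(dH)=w(H,x)\prod_{i=0}^j\delta_H(x_i)\,dH,
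\end{equation}
where $w$ is $t$ times a linear combination of the products $\vol_j([x])^2e_m([x],u)$.

It is essential that these products are polynomials in the points. Put $y_i=x_i-x_0$ and $G=I+zQ(u)$ on $u^\perp$. Jacobi's identity for complementary minors gives
\[
(j!\vol_j([x]))^2\sum_mz^me_m([x],u)=\det G\cdot\det\big(\langle G^{-1}y_a,y_b\rangle\big)_{a,b=1}^j .
\]
Therefore \emph{$w/t$ is a quadratic form in $y_1\wedge\dots\wedge y_j$, whose coefficients are smooth in $u$ if $\partial K$ is $C^\infty_+$.}

We next compute moments. A \emph{pattern} is a $k$-tuple of nonempty sets $I_1,\dots,I_k$ of size at most $d$ with union $\{1,\dots,m\}$. It defines a finite measure on $\HH^k$,
\begin{equation}\label{mu}
\mu=\frac1{m!}\int_{K^m}\I\Big(x_1,\dots,x_m\notin\bigcup_lC(H_l)\Big)\prod_{l=1}^k\omega_{x_{I_l}}(dH_l)\,dx_1\cdots dx_m .
\end{equation}
Let $W=V(\bigcup_lC(H_l))$. The remaining sample points must avoid the caps, so
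\begin{equation}\label{moments}
\E\,\xi_{\Pi_\lambda}^{\otimes k}=\sum\lambda^me^{-\lambda W}\mu,\qquad
\E\,\xi_{K_n}^{\otimes k}=\sum n^{[m]}(1-W)^{n-m}\mu,
\end{equation}
with both sums over all patterns.

Let $\mathcal C_k\subset\HH^k$ be the set of tuples whose closed caps have a connected intersection graph. In the Poisson model, the restrictions of $\xi$ to two sets of hyperplanes are independent if their closed caps cover disjoint regions. Hence the $k$th cumulant measure of $\xi$ vanishes on a product neighbourhood of each tuple outside $\mathcal C_k$ (compare \cite{BY05,GT}). It follows that
\begin{equation}\label{cum}
\cum_kD(\Pi_\lambda)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\int_{\mathcal C_k}\ \bigotimes_{B\in\pi}\E\,\xi^{\otimes B},
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,k\}$. By \eqref{moments} this is a finite linear combination of \emph{terms}
\begin{equation}\label{term}
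\lambda^m\int e^{-\lambda W}d\mu .
\end{equation}
Here $\mu$ is a product of measures \eqref{mu}, one for each block, restricted to $\mathcal C_k$. The quantities $m$ and $W$ are summed over the blocks.

Call a finite positive measure $\nu$ with compact support in $[0,\infty)$ \emph{regular} if $\nu([0,W])$ has an asymptotic expansion in positive powers of $W^{1/(d+1)}$ as $W\downarrow0$. Call a function of $\lambda$ regular if it is a finite linear combination of functions $\lambda^m\int e^{-\lambda W}\nu(dW)$ with $\nu$ regular. The following lemma takes us from $\Pi_\lambda$ to $K_n$.

\begin{lemma}\label{transfer}
Suppose that the first $k$ cumulants of $D(\Pi_\lambda)$ are regular. Then they, and $\E D(\Pi_\lambda)^k$, have asymptotic expansions in integer powers of $\lambda^{1/(d+1)}$. Replacing each $\lambda^\beta$ by $n^{[\beta]}$ in the expansion of $\E D(\Pi_\lambda)^k$ gives an asymptotic expansion of $\E D(K_n)^k$.
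\end{lemma}

\begin{proof}
A convolution of regular measures is regular. To see this, expand the integrand in $(\nu*\nu')([0,W])=\int_{[0,W]}\nu([0,W-y])\,\nu'(dy)$, and integrate each power by parts. So $\E D(\Pi_\lambda)^k$ is regular. It is the Laplace transform of a compactly supported distribution $T$, which is a linear combination of derivatives $\partial^m\nu$ of regular measures.

The first formula in \eqref{moments} represents the same Laplace transform, and hence the same $T$, by derivatives of the images of the measures $\mu$ under $W$. The second formula then says that $\E D(K_n)^k=\langle T,(1-W)_+^n\rangle$ for large $n$. We evaluate this with the regular representation. A summand $W^b$ of $\nu([0,W])$ contributes $\Gamma(b+1)\lambda^{m-b}$ to $\lambda^m\int e^{-\lambda W}d\nu$. It contributes $\Gamma(b+1)n^{[m-b]}$ to $n^{[m]}\int(1-W)_+^{n-m}d\nu$. After an integration by parts, a remainder $O(W^b)$ contributes at most the same orders.
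\end{proof}

Regularity will come from homogeneity. Suppose that each coordinate of $\R^M$ has weight $1$ or $2$. For real $r$, let $\Delta_r$ multiply the coordinates by $r$ or $r^2$ accordingly. Let $|y|$ be a homogeneous norm, so that $|\Delta_ry|=|r||y|$.

\begin{lemma}\label{homog}
Let $\mu_0$ be a Radon measure with $\mu_0(\Delta_rE)=|r|^A\mu_0(E)$ for all $r\ne0$, where $A>0$. Let it be carried by a dilation invariant set $Y$. Suppose that for $y\in Y$ with $|y|=1$ the functions
\[
r\mapsto g(\Delta_ry),\qquad r\mapsto\widetilde W(r,y)=|r|^{-d-1}W(\Delta_ry)
\]
extend smoothly to $[-r_0,r_0]$. Suppose also that each derivative is bounded uniformly in $y$, and that $\widetilde W\ge c>0$. Then for small $\tau>0$
\[
\int_{|y|\le r_0}\I(W\le\tau^{d+1})\,g\,d\mu_0=\tau^A\psi(\tau),
\]
where $\psi$ is smooth and even. This remains true after integration over a compact set of parameters, if the hypotheses hold uniformly on it.
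\end{lemma}

\begin{proof}
In polar coordinates $\mu_0=Ar^{A-1}dr\,\varsigma(dy)$, where $\varsigma$ is finite and invariant under $\Delta_{-1}$. The equation $r\widetilde W(r,y)^{1/(d+1)}=\tau$ has a solution $r=\tau R(\tau,y)$. Here $R$ is positive and uniformly smooth in $\tau$, and $R(-\tau,y)=R(\tau,\Delta_{-1}y)$. The claim holds with
\[
\psi(\tau)=\int R(\tau,y)^A\int_0^1Av^{A-1}g(\Delta_{v\tau R(\tau,y)}y)\,dv\,\varsigma(dy).\qedhere
\]
\end{proof}

Our last tool is a special case of the theorem of Koteck\'y and Preiss \cite{KP}.

\begin{lemma}\label{kp}
Let $Z_a$, $a\in\mathcal A$, be finitely many complex random variables with a dependency graph of maximal degree at most $\mathsf d\ge1$. Suppose that $|Z_a-1|\le R_a$, where the $R_a$ are independent and $\E R_a\le1/(30\mathsf d^2)$. Then $\E\prod_aZ_a\ne0$. Its logarithm, continued from the case $Z_a\equiv1$, has modulus at most $|\mathcal A|$.
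\end{lemma}

\begin{proof}
Expand $\prod_a(1+(Z_a-1))$. The expectation becomes the partition function of disjoint, non-adjacent, connected sets $\gamma\subset\mathcal A$ with weights $z(\gamma)=\E\prod_{a\in\gamma}(Z_a-1)$. At most $(e\mathsf d)^m$ connected sets of size $m$ contain a given vertex. Hence $\sum|z(\gamma')|e^{|\gamma'|}\le|\gamma|$, where the sum is over all $\gamma'$ that meet or neighbour $\gamma$. Under this condition, the theorem of \cite{KP} says that the cluster series for the logarithm converges absolutely. It also says that the clusters containing a given vertex contribute at most $1$.
\end{proof}

\section{Bounds for the cumulants}\label{secbounds}
In this section $\partial K$ is only assumed to be $C^2_+$. Put $\ell=\lceil\log^2n\rceil$ and $\rho=\ell^{-2d}$.

\begin{lemma}\label{bounds}
For every $k\ge1$ we have $\cum_k(nD(\Pi_n))\ll N$ and $\cum_k(nD(K_n))\ll N$. Moreover, there is a variable $0\le Y\le nD(K_n)$, equal to $nD(K_n)$ with probability $1-O(n^{-\infty})$, such that $\Lambda(b)=\log\E e^{bY}$ is holomorphic and $O(N)$ in the complex disc $|b|<\rho$.
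\end{lemma}

\begin{proof}
Take a maximal $\eps$-separated set $\{u_a\}$ in $S^{d-1}$, with Voronoi cells $U_a$. There are $\approx N$ cells. In either model put
\[
Y_{a,i}=n\,\xi\big(U_a\times((i-1)\eps^2,i\eps^2]\big),\qquad i\ge1 .
\]
By \eqref{local}, $Y_{a,i}\ll i^{(d+1)/2}$. By \eqref{caps}, this variable depends only on the sample points within $O(\sqrt i\,\eps)$ of $x(u_a)$. If $Y_{a,i}\neq0$ and $i$ exceeds a constant, then \eqref{caps} also shows that $C(u_a,i\eps^2/2)$ is empty. Hence $\PP(Y_{a,i}\ne0)\ll e^{-ci}$.

In the Poisson model, expand $\cum_k(nD)$ into joint cumulants of the $Y_{a,i}$. Consider the tuples whose largest second index is $i$. By independence, at most $O(Ni^C)$ of them contribute, and each contributes $O(i^Ce^{-ci})$. Summing over $i$ gives the first bound.

Now put $Y_a=\sum_{i\le\ell}Y_{a,i}$ and $Y=\sum_aY_a$, so that $Y_a\ll\ell^{(d+1)/2}$. In both models $Y=nD$ with probability $1-O(n^{-\infty})$, and $nD\ll n$. So the cumulants of $Y$ and $nD$ differ by $O(n^{-\infty})$. We pass to $K_n$ by a saddle point argument, as in analytic de-Poissonization \cite{JS}.

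Let $M_a$ count the Poisson points in $\{x(u)-yu:u\in U_a,\ 0\le y\le\ell\eps^2\}$. For large $n$ these sets are disjoint, and $\E M_a\ll\ell$. Their union is a shell of volume $v=o(1)$, and the points in it determine $Y$. Let $M=\sum_aM_a$, and let $\overline M$ be the total number of points. Apply Lemma \ref{kp} to $Z_a=\exp(bY_a+\zeta M_a)$ for $|b|,|\zeta|\le\rho$. We may take $\mathsf d\ll\ell^{(d-1)/2}$ and $R_a=\exp(C\rho\ell^{(d+1)/2}+\rho M_a)-1$. Thus
\[
G(b,\zeta)=\log\E e^{bY+\zeta M}-\log\E e^{\zeta M}
\]
is holomorphic and $O(N)$ in this polydisc. Since $\overline M-M$ is independent of $(Y,M)$,
\[
\E e^{bY+\zeta(\overline M-n)}=e^{f(\zeta)},\qquad f(\zeta)=n(e^\zeta-1-\zeta)+G(b,\zeta).
\]
Cauchy's estimates give $f''=n(1+o(1))$ uniformly for $|\zeta|\le\rho/2$. By Rouch\'e's theorem, $f'$ has a unique zero $\zeta_0$ there. It depends holomorphically on $b$, and
\[
\zeta_0\ll\frac N{n\rho},\qquad f(\zeta_0)-G(b,0)\ll\frac{N^2}{n\rho^2}.
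\]
By Fourier inversion,
\[
\E\big[e^{bY}\I(\overline M=n)\big]=\frac1{2\pi}\int_{-\pi}^\pi\E e^{bY+(\zeta_0+iy)(\overline M-n)}\,dy .
\]
For $|y|\le\rho/4$ the integrand is $\exp\big(f(\zeta_0)-\tfrac n2y^2(1+o(1))\big)$. This range contributes $(1+o(1))e^{f(\zeta_0)}/\sqrt{2\pi n}$. For other $y$, put $\zeta=\zeta_0+iy$ and $x=\operatorname{Re}\zeta$. We use $|bY|\ll N$ and integrate out the points outside the shell. The modulus of the integrand is at most
\[
\exp\big(O(N)+n(e^x-1-x)-n(1-v)e^x(1-\cos\operatorname{Im}\zeta)\big)\le e^{-cn\rho^2}.
\]
This is negligible, as $f(\zeta_0)\ll N$.

Divide by $\PP(\overline M=n)=(1+o(1))/\sqrt{2\pi n}$. For $K_n$ we get $\E e^{bY}=(1+o(1))e^{f(\zeta_0)}$, uniformly in $b$. So $\Lambda$ is holomorphic and
\[
\Lambda(b)-G(b,0)\ll1+N^2/(n\rho^2).
\]
The right side is $o(N\rho^k)$ for every fixed $k$. By Cauchy's estimates, the $k$th cumulants of $Y$ in the two models differ by $o(N)$.
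\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secmain}
We show that for $k=1,2$ every term \eqref{term} satisfies
\begin{equation}\label{R}
\mu\{W\le\tau^{d+1}\}=\tau^A\psi(\tau),\qquad A\equiv(d+1)(m+k-1)\pmod 2,
\end{equation}
for small $\tau$, with $\psi$ smooth and even. Only small caps matter here. In each case we find coordinates in which $\mu$ is a smooth multiple of a homogeneous measure, and we apply Lemma \ref{homog}. The compact parameter is an orthonormal frame, whose first vector is the normal at the boundary point that we take as origin. All charts below depend smoothly on this frame.

\medskip\noindent\emph{Case 1: one cap.}
Near $x(u)$ the body is $\{b\ge\varphi(z)\}$, where $z\in u^\perp$ and $b$ is the depth. The Morse lemma gives coordinates $\zeta$ with $\varphi=\|\zeta\|^2$. In them the section at depth $t=\tau^2$ is the ball of radius $|\tau|$. So by \eqref{omega}, integrating out the $m$ points gives the density
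\begin{equation}\label{onecap}
|\tau|^{m(d-1)+1}G_1(u,\tau)\,du\,d\tau,\qquad\text{and}\qquad W=|\tau|^{d+1}G_2(u,\tau).
\end{equation}
Here $G_1$ and $G_2$ are smooth, $G_2>0$, and we let $\tau$ take both signs. Lemma \ref{homog} gives \eqref{R} with $A=m(d-1)+2$.

\medskip\noindent\emph{Case 2: the terms of $\E\xi\otimes\E\xi$.}
We integrate a product of two densities \eqref{onecap}, with $m_1+m_2=m$ points, over the pairs of caps that meet. Write the normals as $u$ and $u'=u\cos\alpha+e\sin\alpha$, where $e\perp u$ is a unit vector and $|\alpha|<\pi$. Then $du'=\frac12|\sin\alpha|^{d-2}d\alpha\,de$.

Project onto the plane $L$ spanned by $u$ and $e$, and parametrize the boundary of $K|L$ by its normal angle. The cap with normal angle $\alpha$ and depth $\tau^2$ cuts off the arc with endpoints $\Phi(\alpha,\pm\tau)$. By the Morse lemma, $\Phi$ is smooth, $\Phi(\alpha,0)=\alpha$ and $\partial_\tau\Phi>0$. Two caps meet exactly when their arcs do.

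Let $\tau$ and $\tau'$ have the sign of $\alpha$. The caps then meet if and only if $\alpha$ lies between $0$ and the solution $\Theta(\tau,\tau')$ of $\Phi(\Theta,-\tau')=\Phi(0,\tau)$. This solution is smooth, vanishes at the origin, and has positive partial derivatives. Hence $\Theta=\tau A_1+\tau'A_2$ with smooth positive $A_1,A_2$.

In the coordinates $\tau_1=\tau A_1$, $\tau_2=\tau'A_2$, the domain is the double cone on which $\alpha,\tau_1,\tau_2$ have equal signs and $|\alpha|\le|\tau_1+\tau_2|$. The density is a smooth multiple of
\[
|\alpha|^{d-2}|\tau_1|^{m_1(d-1)+1}|\tau_2|^{m_2(d-1)+1}.
\]
Also $W=|\tau_1|^{d+1}G_3+|\tau_2|^{d+1}G_4$ with smooth positive $G_3,G_4$. Lemma \ref{homog} gives \eqref{R} with $A=(m+1)(d-1)+4$.

\medskip\noindent\emph{Straightening a pencil.}
Let $E$ be a $(d-2)$-flat that meets the interior of $K$ in a set close to $\partial K$. Let $L$ be the plane through the origin orthogonal to $E$. The point $y=E\cap L$ lies at distance $h$ from a unique nearest boundary point of $K|L$, with normal $u\in L$. Take $x(u)$ as origin. Let $b$ be the depth in direction $u$, let $a$ be the other coordinate in $L$, and let $z\in L^\perp$. Locally $K=\{b\ge\varphi(a,z)\}$ and $E=\{a=0,\ b=h\}$. The hyperplane through $E$ with slope $p$ is $b=h+pa$. It meets $K$ where $\varphi(a,z)-pa\le h$.

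Apply the Morse lemma twice, first in $z$ with parameter $a$, then in $a$ with parameter $p$. This gives
\[
\varphi(a,z)=\varphi_1(a)+\|\zeta\|^2,\qquad \varphi_1(a)-pa=\chi(a,p)^2-\chi(0,p)^2 .
\]
Here $\varphi_1(0)=\varphi_1'(0)=0<\varphi_1''(0)$, and $\chi$ is smooth with $\partial_a\chi>0$. Put
\[
\eta=\chi(a,p)-\chi(0,p),\qquad \sigma=-2\chi(0,p).
\]
Then $p\mapsto\sigma$ is an increasing local diffeomorphism fixing $0$, and $a$ is a smooth positive multiple of $\eta$. Furthermore,
\begin{equation}\label{pencil}
\varphi(a,z)-pa=\eta^2-\sigma\eta+\|\zeta\|^2 .
\end{equation}
So every section of the pencil becomes a ball $S(h,\sigma)=\{\eta^2-\sigma\eta+\|\zeta\|^2\le h\}$, and $E$ becomes $\{\eta=0\}$ in each of them. We give $h$ weight $2$ and all of $\sigma,\eta,\zeta$ weight $1$.

\medskip\noindent\emph{Case 3: the terms of $\E\xi^{\otimes2}$, except for a repeated facet.}
The two faces share $i\le d-1$ vertices. Almost everywhere their hyperplanes $H,H'$ are not parallel. Suppose that the closed caps meet but $E=H\cap H'$ misses $K$. Then one of the two sections lies in the open cap of the other hyperplane, and the indicator in \eqref{mu} vanishes. So, up to a null set, $E$ meets the interior of $K$ and the pencil coordinates apply.

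Let $\alpha,\alpha'$ be the normal angles of $H,H'$ in $L$. The Blaschke--Petkantschin formula \cite{SW08} gives
\[
dH\,dH'=c\,|\sin(\alpha-\alpha')|^{d-1}\,dL\,dy\,d\alpha\,d\alpha'.
\]
We integrate over the points first in \eqref{omega} and \eqref{mu}. A vertex of only one face runs over the corresponding section. A common vertex runs over $K\cap E$, with the factor $|\sin(\alpha-\alpha')|^{-1}$.

Now $\sin(\alpha-\alpha')$ is a smooth nonvanishing multiple of $\sigma-\sigma'$, and the weights $w$ are smooth. So $\mu$ is a smooth multiple of $|\sigma-\sigma'|^{d-1-i}$ times Lebesgue measure, on the following set:
\begin{itemize}
\item $h>0$, and the common vertices satisfy $\|\zeta\|^2\le h$;
\item the other vertices on $H$ lie in $S(h,\sigma)$ and satisfy $(\sigma-\sigma')\eta\ge0$;
\item the other vertices on $H'$ lie in $S(h,\sigma')$ and satisfy $(\sigma'-\sigma)\eta\ge0$.
\end{itemize}
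The sign conditions say that a vertex avoids the other cap. This set is invariant under all $\Delta_r$ with $r\ne0$. The measure has degree
\[
A=4+(d-1-i)+(m-i)(d-1)+i(d-2)\equiv(m+1)(d+1)\pmod2 .
\]
It remains to check the hypothesis on $W=V(C(H))+V(C(H')\setminus C(H))$. By \eqref{pencil}, the first volume is the integral over $S(h,\sigma)$ of a smooth multiple of $h-\eta^2+\sigma\eta-\|\zeta\|^2$. The second set is swept out by half-sections of the pencil, with volume element $|a|\,da\,dz\,dp$. Its volume is therefore the integral of a smooth multiple of $|\eta|$ over
\[
\{(\sigma'',\eta,\zeta):\ \sigma''\text{ between }\sigma\text{ and }\sigma',\ (\eta,\zeta)\in S(h,\sigma''),\ (\sigma'-\sigma)\eta\ge0\}.
\]
Rescaling the integration variables by $\Delta_r$ extracts the factor $|r|^{d+1}$ from both integrals. It leaves $r$ only inside smooth functions, integrated over bounded sets. Finally, $W\gg(h+\sigma^2+\sigma'^2)^{(d+1)/2}$, and all point coordinates are $O\big((h+\sigma^2+\sigma'^2)^{1/2}\big)$. So Lemma \ref{homog} applies and gives \eqref{R}.

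\medskip\noindent\emph{Case 4: a repeated facet.}
Here $m=d$ and, for small $W$, $H=H'$. We integrate $c\,t^2\vol_{d-1}([x_1,\dots,x_d])^3$ over $H$ and over $d$ points of $K\cap H$. Let $E$ be the affine hull of $F=[x_1,\dots,x_{d-1}]$. The Blaschke--Petkantschin formula inside $H$ contributes the factor $\vol_{d-2}(F)$, and the pair $(E,H)$ has measure $c\,dL\,dy\,d\alpha$. The integrand becomes
\[
c\,t^2\vol_{d-2}(F)^4\operatorname{dist}(x_d,E)^3 .
\]
Since $\vol_{d-2}(F)^2$ is a polynomial, this is a smooth multiple of $|\eta_d|^3$ in the pencil coordinates. The domain is given by $h>0$, by $\|\zeta\|^2\le h$ for $x_1,\dots,x_{d-1}$, and by $x_d\in S(h,\sigma)$. The volume $W=V(C(H))$ was treated in Case 3. We obtain \eqref{R} with $A=(d-1)^2+6$.

\medskip
This proves \eqref{R}, so the first two cumulants of $D(\Pi_\lambda)$ are regular. By the congruence in \eqref{R}, all exponents in the expansion of the $k$th cumulant lie in $1-k+\theta\mathbb Z$. By Lemma \ref{bounds}, those above $1-k-\theta$ have coefficient zero. Thus
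\begin{equation}\label{poisson}
\cum_kD(\Pi_\lambda)\sim\sum_{i\ge0}c_{k,i}\,\lambda^{1-k-(i+1)\theta}
\end{equation}
for $k=1,2$. Lemma \ref{transfer} now gives
\[
\var D(K_n)\sim\sum_{i\ge0}c_{2,i}\,n^{[-1-(i+1)\theta]}
+\sum_{i,j\ge1}c_{1,i-1}c_{1,j-1}\Big(n^{[-(i+j)\theta]}-n^{[-i\theta]}n^{[-j\theta]}\Big).
\]
By Stirling's series, $n^{[\beta]}\sim n^\beta\big(1-\beta(\beta-1)/(2n)+\cdots\big)$ in powers of $1/n$. The last bracket therefore begins with $-ij\theta^2n^{-1-(i+j)\theta}$. Hence only powers $n^{-1-\theta}n^{-i\theta-l}$ with integers $i,l\ge0$ occur. In the notation of Theorem \ref{main}, the possible indices are $j=2i+(d+1)l$, and
\begin{equation}\label{second}
a_0=c_{2,0},\qquad a_2=c_{2,1}-\theta^2c_{1,0}^2 .
\end{equation}
Taking $\Psi=V_r$, $V_s$ and $V_r+V_s$ gives the expansion of the covariance. For $r=s$, \eqref{order} shows that $a_0>0$. \qed

\section{Proof of Theorem~\ref{ball}}
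We prove \eqref{R} for every $k$. The paraboloid, which is the scaling limit in \cite{SY08,CSY}, is an exact projective image of the ball. So all hyperplanes can be straightened together. We may work in $B^d$, which changes only constant factors.

Fix a term \eqref{term}, and regard $\mu$ as a measure on the $m$ points and the $k$ hyperplanes. Both $\mu$ and $W$ are rotation invariant. Using polar coordinates for $x_1$, we may assume that $x_1$ lies on the negative half of the last coordinate axis. If $W$ is small, then all caps are small. Since they are connected, they all lie near the south pole.

Write a point as $(x',x^{(d)})\in\R^{d-1}\times\R$. The projective map
\[
z=\frac{x'}{1-x^{(d)}},\qquad b=\frac{1+x^{(d)}}{1-x^{(d)}}
\]
takes the ball without its north pole onto $\{b\ge\|z\|^2\}$. Our hyperplanes become graphs $b=\langle p,z\rangle+q$ with small $p$ and $q$. Give $z,p$ weight $1$ and $b,q$ weight $2$. The conditions that points lie in the body, that they avoid the caps of their block, and that the caps are connected are then all invariant under $\Delta_r$, $r\neq0$.

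For a face $x_0,\dots,x_j$ put $J=\|(z_1-z_0)\wedge\dots\wedge(z_j-z_0)\|$, and let
\[
\omega^0_x=J^2\prod_{i=0}^j\delta(b_i-\langle p,z_i\rangle-q)\,dp\,dq .
\]
This is $J$ times Lebesgue measure on the $(d-1-j)$-flat of slopes of the hyperplanes through the face. It is locally bounded and homogeneous of degree $d-1$. By \eqref{omega}, the density of $\omega_x$ with respect to $\omega^0_x$ is a smooth multiple of $w/J^2$.

On a fixed hyperplane, the map $z\mapsto x$ is projective. If $\mathsf l$ is its affine denominator and $T$ is its differential at $z_0$, then
\[
x_i-x_0=\frac{\mathsf l(z_0)}{\mathsf l(z_i)}\,T(z_i-z_0).
\]
Hence $w/J^2$ is a quadratic form in the unit $j$-vector $J^{-1}\bigwedge_i(z_i-z_0)$, with coefficients that are smooth in the coordinates. The dilations change this $j$-vector at most by a sign. So $w/J^2$ satisfies the hypothesis on $g$ in Lemma \ref{homog}.

Let $\mu_0$ be the measure $db_1\prod_{a\ge2}dz_a\,db_a\prod_l\omega^0_{x_{I_l}}$, restricted by the conditions above. It is a Radon measure, homogeneous of degree
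\[
A=2+(m-1)(d+1)+k(d-1)\equiv(d+1)(m+k-1)\pmod 2 .
\]
Near the origin $\mu=g\mu_0$, with $g$ as in Lemma \ref{homog}. The function $W$ is a sum of integrals of a smooth positive density over unions of caps of the paraboloid. Rescaling shows that $\widetilde W$ is uniformly smooth in $r$. It is also bounded below. Indeed, if all caps of a connected configuration are small and one of them touches the axis $z=0$, then all coordinates are small.

This proves \eqref{R}, and so \eqref{poisson} holds for every $k$. By Lemma \ref{transfer}, each moment of $D(K_n)$ has an expansion in integer powers of $n^{1/(d+1)}$. Hence so has each cumulant. By Lemma \ref{bounds}, the expansion of the $k$th cumulant starts no higher than $n^{-k}N$. \qed

\section{Proof of Theorem~\ref{edge}}
Now $\partial K$ is $C^2_+$ and $\Psi=V_s$. By \eqref{order}, $\sigma_n^2=\var(nD(K_n))\approx N$. So Lemma \ref{bounds} gives $\gamma_k\ll N^{1-k/2}$, and it also controls the characteristic function at low frequencies. At high frequencies we condition on everything except a few isolated vertices. This adapts the proofs of the variance lower bounds in \cite{Rei05,BFV}. The use of conditioning to obtain Edgeworth expansions is classical \cite{GH}.

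\begin{lemma}\label{cramer}
There is an event $\mathcal E$ of probability $1-O(n^{-\infty})$ such that
\[
\int_{|b|\ge\rho^4}\big|\E\big[e^{ibnV_s(K_n)}\I(\mathcal E)\big]\big|\,db=O(n^{-\infty}).
\]
\end{lemma}

\begin{proof}
Choose $m\gg N\ell^{1-d}$ directions $v_j$ at mutual distances at least $\ell\eps$. The caps $C(v_j,3\eps^2)$ are disjoint. Let $Z_j$ be the cylinder of points with depth between $\eps^2$ and $2\eps^2$ in direction $v_j$, lying within $c\eps$ of the normal line at $x(v_j)$. For small $c$ it is contained in $K$. Call $j$ \emph{good} if $C(v_j,3\eps^2)$ contains exactly one sample point and that point lies in $Z_j$. Let $P$ be the hull of the sample with these good points removed. Let $\mathcal E$ be the event that at least $c'm$ indices are good and $h_K-h_P\le\ell\eps^2$ everywhere.

For a Poisson sample the indices are good independently, each with probability $\gg1$. If the second condition fails, then by \eqref{caps} one of the caps $C(u_a,\ell\eps^2/2)$ from Section \ref{secbounds} contains only good points. It then contains at most one point. So, for small $c'$, the event $\mathcal E$ fails with probability $O(n^{-\infty})$. Conditioning on having $n$ points costs only a factor $O(\sqrt n)$.

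Condition on all data except the depths $y_j\eps^2$ of the good points. The event $\mathcal E$ is then determined, and the $y_j$ are independent and uniform on $[1,2]$. Write $x_j(y)$ for the position of the $j$th good point at depth $y\eps^2$, and put
\[
\psi_j(y)=n\big(V_s([P,x_j(y)])-V_s(P)\big).
\]
On $\mathcal E$, the good point $x_j$ changes the support function of $P$ only in directions within $O(\sqrt\ell\,\eps)$ of $v_j$, by \eqref{caps}. These sets of directions are separated, and $\xi$ depends locally on the support function. Hence
\[
nV_s(K_n)=nV_s(P)+\sum_{j\text{ good}}\psi_j(y_j).
\]

The volume of the hull of a fixed polytope and one moving point is a convex function of that point \cite{RS}. By Kubota's formula, which expresses $V_s$ as a mean of volumes of projections, $\psi_j$ is convex. On $\mathcal E$, the polytope $P$ contains all points of $K$ at distance at least $\ell\eps^2$ from $\partial K$. In particular, it contains the cross-section $\Gamma$ of the prolonged cylinder $Z_j$ at depth $2\ell\eps^2$. So $\psi_j(2\ell)=0$.

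To bound $\psi_j(2)$ from below, shrink the cone $[x_j(2),\Gamma]$ towards its apex by the factor $1/(20\ell)$. The small cone has depth at most $2.1\eps^2$ in direction $v_j$, while $P$ has depth at least $3\eps^2$. By \eqref{caps}, every direction within $c''\eps$ of $v_j$ separates the two. The $s$-dimensional subspaces containing such a direction have Haar measure $\gg\eps^{d-s}$ \cite[Lemma 1]{BFV}. The small cone contains an ellipsoid with one semiaxis $\gg\eps^2$ and the others $\gg\eps/\ell$. So each of its $s$-dimensional projections has volume $\gg\eps^2(\eps/\ell)^{s-1}$. Kubota's formula yields $\psi_j(2)\gg\ell^{1-s}$.

By convexity, $-\psi_j'\gg\ell^{-s}$ on $[1,2]$. Thus $\psi_j(y_j)$ has a density that is monotone on its support and $O(\ell^s)$. Its characteristic function $\chi_j$ therefore satisfies $|\chi_j(b)|\le T/(2|b|)$ with $T=C\ell^s$. Iterating the inequality $1-|\chi_j(2b)|^2\le4(1-|\chi_j(b)|^2)$ gives
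\[
|\chi_j(b)|\le1-\frac{b^2}{16T^2}\qquad\text{for }|b|\le T .
\]
There are at least $c'm$ good indices, and $m$ exceeds a positive power of $n$. Hence the integral of $\prod_j|\chi_j|$ over $|b|\ge\rho^4$ is $O(n^{-\infty})$, uniformly on $\mathcal E$.
\end{proof}

Put $\chi(t)=\E[e^{itX_n}\I(\mathcal E)]$. For $|t|\le\rho^4\sigma_n$ we may drop the indicator and replace $nD(K_n)$ by the variable $Y$ of Lemma \ref{bounds}. The error is $O(n^{-\infty})$. The Taylor series of $\Lambda$, cut off after order $k$, has remainder $O(N(|b|/\rho)^{k+1})$ for $|b|\le\rho/2$.

Take $k=r+3$ and $b=-it/\sigma_n$. For $|t|\le\log n$ we get
\[
\chi(t)=\exp\Big(-\frac{t^2}2+\sum_{j=3}^{r+3}\frac{\gamma_j}{j!}(it)^j\Big)+O\big(\ell^CN^{-\frac{r+2}2}\big)
=\int e^{ity}g_{r+1}(y)\,dy+O\big(\ell^CN^{-\frac{r+2}2}\big).
\]
Take $k=2$. For $|t|\le\rho^4\sigma_n$ we get $|\chi(t)|\le e^{-t^2/4}+O(n^{-\infty})$. Together with Lemma \ref{cramer}, this shows that the integral of $|\chi|$ over $|t|\ge\log n$ is $O(n^{-\infty})$. The same is clearly true of the Fourier transform of $g_{r+1}$.

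By Fourier inversion, the law of $X_n$ restricted to $\mathcal E$ has a density, which differs from $g_{r+1}$ by $O(\ell^CN^{-(r+2)/2})$ uniformly. Integrating over $|y|\le\log n$ costs one more logarithm. Outside this interval $|g_{r+1}|$ has integral $O(n^{-\infty})$. Since $g_{r+1}$ has total integral $1$, the probability that $X_n$ falls outside is also $O(\ell^{C+1}N^{-(r+2)/2})$. Hence the law of $X_n$ is within $o(N^{-(r+1)/2})$ of $g_{r+1}$ in total variation. Finally, $\int|g_{r+1}-g_r|\ll N^{-(r+1)/2}$ by the bounds on the $\gamma_k$. \qed

\end{document}
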